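\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\one{\mathbf{1}}

\begin{document}
\title{The contact process on a recurrent network\\ has no weak survival phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical rates for global and local survival of the contact
process coincide on every graph on which simple random walk is recurrent. No
assumption is made on symmetry, degrees or volume growth. The same holds for
arbitrary recovery rates and any symmetric infection rates that form a recurrent
network, and so for every bounded environment on $\Z^2$. Outside a countable set
of infection parameters, the process has at most two extremal invariant measures.
\end{abstract}

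\section{Introduction}

This paper gives a geometric obstruction to the intermediate phase of the contact
process, in which the infection survives but eventually leaves every finite set.
It continues the study of contact processes without spatial symmetry carried out
by Liggett~\cite{lig91}, Salzano and Schonmann~\cite{ss1,ss2}, and Pemantle and
Stacey~\cite{ps}.

A \emph{network} is a countably infinite set $V$ with symmetric weights
$w(x,y)=w(y,x)\ge0$, such that $w(x,x)=0$ and $\sum_y w(x,y)<\infty$ for every
$x$, and such that the pairs of positive weight form a connected graph. It is
\emph{recurrent} if the random walk that steps from $x$ to $y$ with probability
proportional to $w(x,y)$ is recurrent. A locally finite connected graph is
regarded as a network with weight one on each edge.

Fix a network, recovery rates $\delta:V\to(0,\infty)$ and a parameter
$\lambda>0$. In the contact process~\cite{harris,lig99}, an infected vertex $x$
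recovers at rate $\delta(x)$ and infects $y$ at rate $\lambda w(x,y)$. Let
$\xi^A_\lambda(t)$ be the infected set at time $t$ when the initial set is $A$.
For finite $A$ and a vertex $o$, the probabilities of global and local survival
are
\begin{align*}
\theta_\lambda(A)&:=\P\big(\xi^A_\lambda(t)\neq\varnothing\text{ for all }t\big),\\
\rho_\lambda(A)&:=\P\big(o\in\xi^A_\lambda(t)\text{ for arbitrarily large }t\big).
\end{align*}
Both are non-decreasing in $\lambda$, and $\rho_\lambda\le\theta_\lambda$. The
critical rates
\[
\lambda_{\rm glob}:=\inf\{\lambda:\theta_\lambda(A)>0\},\qquad
\lambda_{\rm loc}:=\inf\{\lambda:\rho_\lambda(A)>0\}
\]
depend neither on $o$ nor on the finite non-empty set $A$. When
$\lambda_{\rm glob}<\lambda_{\rm loc}$, the interval between them is called the
weak survival phase.

Deciding which graphs have such a phase is a problem that goes back to
Pemantle~\cite{pem}; see also~\cite{lyons} and the introduction of~\cite{swart}.
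We recall what is known in the directions relevant here.

\begin{enumerate}
\item With constant rates, the two thresholds coincide on $\Z^d$, by the work of
Bezuidenhout and Grimmett~\cite{bg}. Their proof uses the translations and
reflections of the lattice. The thresholds differ on regular trees of degree at
least three~\cite{pem,lig96,stacey}.
\item Exponential growth does not force a weak survival phase~\cite{ps}, and
amenability does not prevent one. For the latter, attach a half-line to a regular
tree of large degree.
\item Inhomogeneous nearest-neighbor processes on $\Z$ are treated
in~\cite{lig91}. In higher dimensions there are results for particular random
environments, such as independent rates on a half-space~\cite{yc}, and stationary
rates that all exceed the homogeneous critical value~\cite{gm}.
\item Salzano and Schonmann~\cite{ss1,ss2} study the identity
$\theta_\lambda=\rho_\lambda$ on general graphs, and its consequences for
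invariant measures. They show that $\theta_\lambda$ can be discontinuous at or
above the threshold.
\item The analogous question for Bernoulli percolation is whether $G\times\Z$ can
have infinitely many infinite clusters. Benjamini and Kozma~\cite{bk} exclude this
when every finite subset of $G$ is separated from infinity by a bounded number of
edges, and call for a stronger result. Their hypothesis implies recurrence, but it
fails for $G=\Z^2$.
\end{enumerate}

To our knowledge, the literature does not decide whether a weak survival phase can
occur on a recurrent graph. Our main result is that it cannot.

\begin{theorem}\label{thm:main}
Consider a recurrent network with arbitrary recovery rates.
\begin{itemize}
\item[(a)] For all $0<\lambda<\lambda'$ and all finite $A$, we have
$\theta_\lambda(A)\le\rho_{\lambda'}(A)$. In particular,
$\lambda_{\rm glob}=\lambda_{\rm loc}$.
\item[(b)] For every $\lambda$ outside a countable set, we have
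$\theta_\lambda(A)=\rho_\lambda(A)$ for all finite $A$, and every invariant
probability measure is a convex combination of the upper invariant measure and the
point mass at $\varnothing$.
\end{itemize}
\end{theorem}

The theorem applies to every infinite connected subgraph of $\Z^2$ with bounded
weights, deterministic or random. It applies to long-range networks with
$w(x,y)\le C|x-y|^{-2}$ on $\Z$, or $w(x,y)\le C|x-y|^{-4}$ on $\Z^2$. It covers
graphs of unbounded degree, such as the uniform infinite planar
triangulation~\cite{ggn}. It also covers graphs of arbitrarily fast growth, since
attaching a finite graph at each vertex preserves recurrence.

The proof compares two facts about the expected time for which a vertex is
infected. First, if the infection survives on a recurrent network, this
expectation is infinite. To see this we run two independent copies of the process
in alternation, keeping them at the same electrical potential so that they often
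overlap. Infinite expectation is not local survival, since it may come from rare
visits to regions that hold the infection for a very long time. The second fact
deals with this: the expectation becomes finite once we lower $\lambda$ slightly
and delete the vertices that are likely to infect $o$. An infection that does not
survive locally eventually stops using those vertices.

The first fact is related to the resistance bound of Lyons, Pemantle and
Peres~\cite{lpp} for first-passage percolation. The second uses a ghost field, as
in~\cite{ab,aj}, and an idea of Vanneuville~\cite{van}: conditioning on missing a
sparse ghost field costs less than a small decrease of the parameter. We implement
this idea by taking the logarithm of a harmonic function, which inverts a
transformation used by Swart~\cite{swart2}.

\subsection{Open questions}

Theorem~\ref{thm:main} settles the recurrent case of the problem. It does not
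classify the transient graphs, and part~(b) omits countably many parameters,
possibly including the critical one. We have not been able to answer the
following.

\textbf{Question 1.} Does $\theta_\lambda=\rho_\lambda$ hold for every $\lambda$
on a recurrent network?

\textbf{Question 2.} Is $\lambda_{\rm glob}=\lambda_{\rm loc}$ on every graph of
bounded degree and subexponential growth?

\subsection{Organization of the paper}

After fixing notation, we state the two facts above in Section~\ref{s:main}, as
Theorems~\ref{thm:lower} and~\ref{thm:upper}, and deduce Theorem~\ref{thm:main}
from them. Section~\ref{s:levels} introduces an auxiliary process that tracks the
potential reached by the infection. It is used in Section~\ref{s:lower} to prove
Theorem~\ref{thm:lower}. Theorem~\ref{thm:upper} is proved in
Section~\ref{s:upper}.

\subsection{Notation, graphical construction}

We write $x$ for $\{x\}$, and put $w(A,x):=\sum_{y\in A}w(y,x)$. For a finite set
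$\Lambda\ni o$, the effective resistance $R(o,\Lambda)$ between $o$ and
$V\setminus\Lambda$ is defined by
\begin{equation}\label{eq:res}
\frac1{R(o,\Lambda)}=\min\Big\{\frac12\sum_{x,y}w(x,y)(f(x)-f(y))^2:\
f(o)=0,\ f=1\text{ off }\Lambda\Big\}.
\end{equation}
The network is recurrent if and only if $\sup_\Lambda R(o,\Lambda)=\infty$ for
one, equivalently every, vertex $o$; see~\cite[Chapter~2]{lp}. Restricting $f$
in~\eqref{eq:res} shows that an infinite connected subset of a recurrent network,
with the induced weights, is recurrent.

All processes are built from the following independent Poisson processes. Recovery
marks occur at $x$ at rate $\delta(x)$. For each ordered pair $(x,y)$ there is a
process on $[0,\infty)^2$ of intensity $w(x,y)\,dt\,d\ell$, and a point $(t,\ell)$
of it with $\ell\le\lambda$ is a $\lambda$-arrow from $x$ to $y$ at time $t$. A
$\lambda$-path moves forward in time, avoids recovery marks, and changes vertex
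finitely many times, always along $\lambda$-arrows. For $A\subset W\subset V$, let
$\xi^A_{W,\lambda}(t)$ be the set of vertices reached at time $t$ by
$\lambda$-paths that start in $A$ at time zero and stay in $W$. This is the
process confined to $W$, and we omit $W$ when $W=V$.

The set $\xi^A_{W,\lambda}(t)$ is increasing in $W$ and $\lambda$, and is the
union of the sets $\xi^x_{W,\lambda}(t)$ over $x\in A$. If $W$ is finite, the
extinction time has finite mean. Since $w$ is symmetric, reversing time gives the
duality relation
\begin{equation}\label{eq:dual}
\P\big(\xi^A_{W,\lambda}(t)\cap B\ne\varnothing\big)
=\P\big(\xi^B_{W,\lambda}(t)\cap A\ne\varnothing\big),\qquad A,B\subset W.
\end{equation}
Hence the function
\[
g_{W,\lambda}(A,B):=\int_0^\infty
\P\big(\xi^A_{W,\lambda}(t)\cap B\ne\varnothing\big)\,dt
\]
is symmetric in $A$ and $B$. The upper invariant measure $\bar\nu_\lambda$ is the
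limit law of $\xi^V_\lambda(t)$. By~\eqref{eq:dual}, it satisfies
$\bar\nu_\lambda\{\eta:\eta\cap A\ne\varnothing\}=\theta_\lambda(A)$ for finite
$A$.

We will use the Harris--FKG inequality for Poisson
processes~\cite[Theorem~20.4]{lastp}: two bounded functions that both decrease
when arrows are added, and both increase when recovery marks are added, have
non-negative covariance.

Finally, we say that there is \emph{no explosion} if, for every $\lambda$ and
every finite initial set, almost surely only finitely many vertices are infected
in each bounded time interval. The process is then a non-explosive Markov chain on
the finite subsets of $V$. This is always the case on a recurrent network, by
Corollary~\ref{cor:noexp} below.

\section{Proof of main result}\label{s:main}

The next two theorems do not assume recurrence. The first bounds the expected
occupation time from below.

\begin{theorem}\label{thm:lower}
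On any network, let $\Lambda\ni o$ be finite, and let $p$ be the probability that
$\xi^o_\lambda$ ever infects a vertex outside $\Lambda$. Then
\[
g_{\Lambda,\lambda}(o,o)\ge\frac{p^2\,R(o,\Lambda)}{4\lambda}.
\]
\end{theorem}

For the second, fix $0<\lambda<\lambda'$ and $o\in V$, and define
\begin{equation}\label{eq:Z}
\begin{gathered}
q:=\sqrt{\lambda/\lambda'},\qquad
h(x):=\P\big(o\in\xi^x_{\lambda'}(t)\text{ for some }t\ge0\big),\\
Z:=\{x\in V:h(x)\le(1-q)/2\}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:upper}
If there is no explosion, then $g_{Z,\lambda}(v,v)<\infty$ for every $v\in Z$.
\end{theorem}

We also need a standard consequence of L\'evy's zero--one law.

\begin{lemma}\label{lem:levy}
Let $\mathcal A$ and $\mathcal B$ be sets of states of a non-explosive
continuous-time Markov chain. Suppose that from every state of $\mathcal A$ the
chain visits $\mathcal B$ with probability at least $c>0$. Then almost surely, if
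the chain visits $\mathcal A$ at arbitrarily large times, it also visits
$\mathcal B$ at arbitrarily large times.
\end{lemma}

\begin{proof}
Let $E_n$ be the event that $\mathcal B$ is visited at some time at least $n$. For
$t\ge n$, the conditional probability of $E_n$ given the history up to time $t$ is
at least $c$ if the state at time $t$ is in $\mathcal A$. As $t\to\infty$ through
the rationals, this conditional probability converges almost surely to
$\one_{E_n}$. Every visit to $\mathcal A$ contains a rational time. So, on the
event that $\mathcal A$ is visited at arbitrarily large times, every $E_n$ occurs
almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Suppose that $\theta_\lambda(A)>\rho_{\lambda'}(A)$, and define $Z$
by~\eqref{eq:Z}. With positive probability, $\xi^A_\lambda$ survives while
$\xi^A_{\lambda'}$ contains $o$ only during a bounded set of times.

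Apply Lemma~\ref{lem:levy} to $\xi^A_{\lambda'}$, taking for $\mathcal A$ the
finite sets not contained in $Z$, and for $\mathcal B$ those containing $o$. On
the event just described we get, almost surely,
\[
\varnothing\ne\xi^A_\lambda(t)\subset\xi^A_{\lambda'}(t)\subset Z
\qquad\text{for all large }t.
\]
So there is an integer $n$ such that this holds for all $t\ge n$ with positive
probability. By the Markov property at time $n$, there is a finite $B\subset Z$
such that $\xi^B_{Z,\lambda}$ survives with positive probability. As $B$ is
finite, some $v\in B$ satisfies
\[
\alpha:=\P\big(\xi^v_{Z,\lambda}(t)\ne\varnothing\text{ for all }t\big)>0.
\]

Let $W$ be the connected component of $v$ in $Z$, so that
$\xi^v_{Z,\lambda}=\xi^v_{W,\lambda}$. A surviving process almost surely leaves
every finite set. Thus $W$ is infinite, and is a recurrent network. Writing $R_W$
for its resistances, Theorem~\ref{thm:lower} applied to $W$ gives
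\[
g_{Z,\lambda}(v,v)\ge g_{\Lambda,\lambda}(v,v)
\ge\frac{\alpha^2R_W(v,\Lambda)}{4\lambda}
\]
for every finite $\Lambda\subset W$ containing $v$. The supremum of the right-hand
side is infinite, which contradicts Theorem~\ref{thm:upper}.

This proves $\theta_\lambda(A)\le\rho_{\lambda'}(A)$, and so
$\lambda_{\rm loc}\le\lambda_{\rm glob}$. The reverse inequality always holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
There are countably many finite sets $A$, and each function
$\lambda\mapsto\rho_\lambda(A)$ is monotone. Hence all these functions are
continuous at every $\lambda$ outside a countable set. Fix such a $\lambda$.
Letting $\lambda'\downarrow\lambda$ in part~(a) gives
$\theta_\lambda(A)=\rho_\lambda(A)$.

The statement on invariant measures follows by a known argument
(compare~\cite{ss1}), which we include. Let $\mu$ be invariant, and put
\[
f(A):=\mu\{\eta:\eta\cap A\ne\varnothing\},\qquad
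a:=\mu\{\eta:\eta\ne\varnothing\}=\sup_{B\text{ finite}}f(B).
\]
Invariance and~\eqref{eq:dual} give $f(A)=\E f(\xi^A_\lambda(t))$. So
$f(\xi^A_\lambda(t))$ is a bounded martingale, and it converges almost surely. On
extinction, the limit is zero. On survival there is almost surely local survival,
and then Lemma~\ref{lem:levy} shows that each finite set $B$ is entirely infected
at arbitrarily large times. The limit is therefore $a$.

It follows that $f(A)=a\theta_\lambda(A)$ for all finite $A$. These numbers
determine $\mu$, so $\mu$ is the mixture of $\bar\nu_\lambda$ and the point mass
at $\varnothing$ with weights $a$ and $1-a$.
\end{proof}

\section{Estimates for the level process}\label{s:levels}

In this section and the next, we fix a network, a finite set $\Lambda\ni o$ and
$\lambda>0$. We abbreviate $R=R(o,\Lambda)$ and
$\xi_t=\xi^o_{\Lambda,\lambda}(t)$.

\subsection{Levels of the potential}

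Let $\varphi:V\to[0,1]$ be the minimizer in~\eqref{eq:res}. It satisfies
\[
\sum_yw(x,y)(\varphi(y)-\varphi(x))=
\begin{cases}1/R&\text{if }x=o,\\ 0&\text{if }x\in\Lambda\setminus o.\end{cases}
\]
Let $0=s_0<s_1<\dots<s_k=1$ be the values taken by $\varphi$, and let
$S_i:=\{x:\varphi(x)\le s_i\}$. For $i<k$ we have $o\in S_i\subset\Lambda$, and we
define
\[
\Delta_i:=s_{i+1}-s_i,\qquad
j_i(x):=\sum_{y\notin S_i}w(x,y)(\varphi(y)-\varphi(x))\ge0,\quad x\in S_i.
\]
Thus $j_i(x)$ is the current leaving $S_i$ through $x$. When the equation for
$\varphi$ is summed over $x\in S_i$, the terms with $y\in S_i$ cancel, and we
obtain
\begin{equation}\label{eq:current}
\sum_{x\in S_i}j_i(x)=\frac1R,\qquad 0\le i<k.
\end{equation}

\subsection{The level process}

We attach to $\xi_t$ a non-decreasing \emph{level} $I_t\in\{0,\dots,k\}$, with
$I_0=0$. Level $k$ is absorbing. While $I_t=i<k$, the level can change in two
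ways.
\begin{itemize}
\item \emph{Crossings.} If a $\lambda$-arrow goes from a vertex of $\xi_t$ to a
vertex $y\notin S_i$, the level jumps to the index $m>i$ with $\varphi(y)=s_m$.
This applies whether or not $y\in\Lambda$.
\item \emph{Ticks.} Each $x\in\xi_t$ produces a tick at rate
$\lambda j_i(x)/\Delta_i$, using independent extra randomness. A tick changes the
level to $i+1$ and leaves $\xi_t$ unchanged.
\end{itemize}
The first rule ensures that $\xi_t\subset S_{I_t}$ at all times, so the tick rates
are well defined. The pair $(\xi_t,I_t)$ is a finite Markov chain, and the level
has no influence on the evolution of $\xi_t$.

Let $\sigma$ be the first time at which the unconfined process $\xi^o_\lambda$
infects a vertex outside $\Lambda$. The confined and unconfined processes agree
before $\sigma$, and $\varphi=1$ outside $\Lambda$. Therefore
\begin{equation}\label{eq:exit}
I_t=k\qquad\text{on }\{\sigma\le t\}.
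\end{equation}
Write $s_{I_t}=X_t+Y_t$, where $X_t$ is the sum of the increments of $s_I$ up to
time $t$ caused by ticks, and $Y_t$ is the sum of those caused by crossings.

\begin{lemma}\label{lem:XY}
For every $t\ge0$, we have $\E Y_t\le\E X_t\le\lambda t/R$.
\end{lemma}

\begin{proof}
In a state $(A,i)$ with $i<k$ and $A\subset S_i$, the drift of $X$ is
$\lambda\sum_{x\in A}j_i(x)$. By~\eqref{eq:current}, this is at most $\lambda/R$.
The drift of $Y$ is
\[
\lambda\sum_{x\in A}\sum_{y\notin S_i}w(x,y)(\varphi(y)-s_i),
\]
which is at most the drift of $X$, because $\varphi(x)\le s_i$ for $x\in A$. Both
drifts vanish at level $k$. Integrating over $[0,t]$ gives the result.
\end{proof}

The following consequence can also be obtained from~\cite{lpp}.

\begin{corollary}\label{cor:noexp}
On a recurrent network there is no explosion.
\end{corollary}

\begin{proof}
By~\eqref{eq:exit} and Lemma~\ref{lem:XY},
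\[
\P(\sigma\le t)\le\E s_{I_t}\le\frac{2\lambda t}{R(o,\Lambda)}.
\]
The right-hand side can be made arbitrarily small by the choice of $\Lambda$. So,
almost surely, $\xi^o_\lambda$ stays in some finite set during $[0,t]$. The vertex
$o$ is arbitrary, and a process started from a finite set is a finite union of
such processes.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{s:lower}

For $i<k$ and $x\in S_i$, let $\pi_i(x)$ be the probability that the level visits
$i$ and leaves it through a tick produced by $x$. Put
\[
\pi_i:=\sum_{x\in S_i}\pi_i(x),\qquad
T_i(x):=\E\int_0^\infty\one\{I_t=i,\ x\in\xi_t\}\,dt.
\]
There is at most one tick at each level, so $\pi_i(x)$ is the expected number of
ticks produced by $x$ at level $i$. This gives
\begin{equation}\label{eq:tick}
\pi_i(x)=\frac{\lambda j_i(x)}{\Delta_i}\,T_i(x).
\end{equation}
Moreover, Lemma~\ref{lem:XY} and~\eqref{eq:exit} give
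\begin{equation}\label{eq:half}
\sum_{i<k}\Delta_i\pi_i=\E X_\infty\ge\frac12\,\E[X_\infty+Y_\infty]\ge\frac p2.
\end{equation}

Define the almost surely finite stopping times
\[
\tau_i:=\inf\{t:I_t\ge i\text{ or }\xi_t=\varnothing\},\qquad 0\le i\le k,
\]
and let $A_i:=\xi_{\tau_i}$. Let $(A_0',\dots,A_k')$ be an independent copy of
$(A_0,\dots,A_k)$. With $g=g_{\Lambda,\lambda}$, set
\[
a(i,m):=\E\,g(A_i,A_m').
\]
These numbers are finite and non-negative, and $a(0,0)=g(o,o)$. Since $g$ is
symmetric, $a(i,m)=a(m,i)$. The next lemma advances one copy by a level, and then
lets the other catch up.

\begin{lemma}\label{lem:step}
For $0\le i<k$,
\[
a(i,i)-a(i+1,i+1)\ge\frac R\lambda\,\Delta_i\,\pi_i^2.
\]
\end{lemma}

\begin{proof}
Fix $B\subset\Lambda$. By the strong Markov property,
\[
\E\,g(A_i,B)=\E\int_{\tau_i}^\infty\one\{\xi_t\cap B\ne\varnothing\}\,dt,
\]
and likewise for $i+1$. Hence
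\begin{equation}\label{eq:D}
D(B):=\E\,g(A_i,B)-\E\,g(A_{i+1},B)
=\E\int_{\tau_i}^{\tau_{i+1}}\one\{\xi_t\cap B\ne\varnothing\}\,dt\ge0.
\end{equation}
If $I_t=i$ and $\xi_t\ne\varnothing$, then $\tau_i\le t<\tau_{i+1}$. It follows
that
\begin{equation}\label{eq:DT}
D(B)\ge T_i(x)\qquad\text{for every }x\in B\cap S_i.
\end{equation}

Averaging~\eqref{eq:D} with $B=A_i'$ gives $a(i,i)\ge a(i+1,i)=a(i,i+1)$.
Averaging it with $B=A'_{i+1}$ then gives
\[
a(i,i)-a(i+1,i+1)\ge a(i,i+1)-a(i+1,i+1)=\E\,D(A_{i+1}).
\]
If level $i$ is left through a tick produced by $x$, then this tick occurs at time
$\tau_{i+1}$, and $x\in A_{i+1}$. These events are disjoint for distinct $x$. So,
by~\eqref{eq:DT} and~\eqref{eq:tick},
\[
\E\,D(A_{i+1})\ge\sum_{x\in S_i}\pi_i(x)T_i(x)
=\frac{\Delta_i}\lambda\sum_{x\in S_i:\,j_i(x)>0}\frac{\pi_i(x)^2}{j_i(x)}.
\]
Since $\pi_i(x)=0$ whenever $j_i(x)=0$, the Cauchy--Schwarz inequality
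and~\eqref{eq:current} show that the last sum is at least $R\pi_i^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Sum Lemma~\ref{lem:step} over $i$. Using $\sum_{i<k}\Delta_i=1$, Jensen's
inequality and~\eqref{eq:half}, we find
\[
g(o,o)\ge\frac R\lambda\sum_{i<k}\Delta_i\pi_i^2
\ge\frac R\lambda\Big(\sum_{i<k}\Delta_i\pi_i\Big)^2
\ge\frac{Rp^2}{4\lambda}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{s:upper}

Assume that there is no explosion. Let $q$, $h$ and $Z$ be as in~\eqref{eq:Z}, and
fix $v\in Z$. Note that $o\notin Z$, since $h(o)=1$. By connectedness,
\[
r:=\P\big(o\in\xi^v_{\lambda'}(t)\text{ for some }t\le1\big)>0.
\]
Put $\kappa:=r(1-q)/2$. For finite $A\subset V$, define
\[
H^A:=\inf\{t:o\in\xi^A_{\lambda'}(t)\},\qquad
\ell^A:=\int_0^\infty\one\{v\in\xi^A_{\lambda'}(t)\}\,dt,
\]
\[
F^A:=e^{-\kappa\ell^A}\,\one\{H^A=\infty\},\qquad u(A):=\E F^A.
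\]
In words, $u(A)$ is the probability that the process with parameter $\lambda'$
never infects $o$ and misses an independent Poisson process of ghost marks placed
at $v$ at rate $\kappa$.

\begin{lemma}\label{lem:ratio}
For every finite $A\subset V$ and every $x\in Z$,
\[
q\,u(A)\le u(A\cup x)\le u(A).
\]
\end{lemma}

\begin{proof}
The second inequality holds by monotonicity. For the first, we begin by showing
that $u(x)\ge q$.

In the process $\xi^x_{\lambda'}$, let $\sigma_1$ be the first time at which $v$
is infected, and let $\sigma_{n+1}$ be the first such time that is at least
$\sigma_n+1$. Given $\sigma_n<H^x$, the strong Markov property and monotonicity
show that $H^x\le\sigma_n+1$ with probability at least $r$. Hence
$\P(\sigma_n<H^x)\le(1-r)^{n-1}$. The intervals $[\sigma_n,\sigma_n+1]$ with
$\sigma_n<\infty$ cover all times at which $v$ is infected, so
\[
\E\big[\ell^x\,\one\{H^x=\infty\}\big]\le\sum_{n\ge1}\P(\sigma_n<H^x)\le\frac1r.
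\]
As $e^{-z}\ge1-z$, we conclude that $u(x)\ge1-h(x)-\kappa/r\ge q$.

Next, $\ell^{A\cup x}\le\ell^A+\ell^x$ and $H^{A\cup x}=\min(H^A,H^x)$, so
$F^{A\cup x}\ge F^AF^x$. Both $F^A$ and $F^x$ decrease when arrows are added and
increase when recovery marks are added. The Harris--FKG inequality now gives
$u(A\cup x)\ge u(A)u(x)\ge q\,u(A)$.
\end{proof}

Since $u(\varnothing)=1$, the lemma shows that $\Phi(A):=-\log u(A)$ is finite and
non-negative for finite $A\subset Z$. For such $A$, write
\[
\begin{aligned}
a_x&:=\Phi(A\cup x)-\Phi(A),&& x\in Z\setminus A,\\
b_x&:=\Phi(A)-\Phi(A\setminus x),&& x\in A.
\end{aligned}
\]
By the lemma again, all these increments lie in $[0,\log(1/q)]$. The generator
$\mathcal L$ of the process with parameter $\lambda$ confined to $Z$ acts on
$\Phi$ by
\[
\mathcal L\Phi(A)=\lambda\sum_{x\in Z\setminus A}w(A,x)\,a_x
-\sum_{x\in A}\delta(x)\,b_x.
\]

\begin{lemma}\label{lem:drift}
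For every finite $A\subset Z$, we have
$\mathcal L\Phi(A)\le-q\kappa\,\one\{v\in A\}$.
\end{lemma}

\begin{proof}
The case $A=\varnothing$ is trivial. Otherwise, since $o\notin A$, conditioning on
the first jump of the unconfined process $\xi^A_{\lambda'}$ gives
\begin{multline*}
\sum_{x\in A}\delta(x)\big(u(A\setminus x)-u(A)\big)
-\lambda'\sum_{x\in V\setminus A}w(A,x)\big(u(A)-u(A\cup x)\big)\\
=\kappa\,\one\{v\in A\}\,u(A).
\end{multline*}
Here $u$ vanishes on sets containing $o$. Every term of the second sum is
non-negative, so omitting those with $x\notin Z$ can only increase the left-hand
side. After dividing by $u(A)$, we get
\[
\sum_{x\in A}\delta(x)(e^{b_x}-1)
-\lambda'\sum_{x\in Z\setminus A}w(A,x)(1-e^{-a_x})\ge\kappa\,\one\{v\in A\}.
\]
For $0\le z\le\log(1/q)$, we have $e^z-1\le z/q$ and $1-e^{-z}\ge qz$. Therefore
\[
\frac1q\sum_{x\in A}\delta(x)\,b_x
-q\lambda'\sum_{x\in Z\setminus A}w(A,x)\,a_x\ge\kappa\,\one\{v\in A\}.
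\]
Multiplying by $q$ and recalling that $q^2\lambda'=\lambda$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $J_n$ be the minimum of $n$ and the time of the $n$th jump of
$\xi^v_{Z,\lambda}$. Each jump changes $\Phi$ by at most $\log(1/q)$, so Dynkin's
formula applies at $J_n$. Together with Lemma~\ref{lem:drift}, it gives
\[
0\le\E\,\Phi\big(\xi^v_{Z,\lambda}(J_n)\big)
\le\Phi(v)-q\kappa\,\E\int_0^{J_n}\one\{v\in\xi^v_{Z,\lambda}(t)\}\,dt.
\]
There is no explosion, so $J_n\uparrow\infty$ almost surely. By monotone
convergence,
\[
g_{Z,\lambda}(v,v)\le\frac{\Phi(v)}{q\kappa}\le\frac{\log(1/q)}{q\kappa}<\infty.
\qedhere
\]
\end{proof}

\end{document}
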